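\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}

\title{Parallel Iterative Rounding\\ Applied to Survivable Network Design}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that survivable network design, with arbitrary costs and arbitrary
pairwise edge-connectivity requirements, has a $(4+\eps)$-approximation
algorithm in RNC. The known constant-factor algorithms for this problem use
iterative rounding, which is guaranteed to fix only one edge per round.
We prove that when the rounding threshold is lowered from $1/2$ to just under
$1/4$, logarithmically many rounds suffice. We then parallelize the two
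remaining tasks: a primal-dual method approximately solves the exponentially
large linear program, and a random walk makes its solution nearly basic.
\end{abstract}

\section{Introduction}

Khuller, Vishkin, and Young \cite{KVY} parallelized the primal-dual algorithm
for weighted vertex cover, and offered the result as evidence that
approximation techniques based on linear programming can run in
polylogarithmic time. A much harder test of that idea is {\em survivable
network design}, also called the generalized Steiner network problem. One
must find a cheapest subgraph having $r(a,b)$ edge-disjoint paths between
each pair $a,b$ of vertices. This too is a covering problem with a sequential
$2$-approximation. But it has exponentially many constraints, and no
primal-dual algorithm is known to achieve a constant ratio, even
sequentially. The ratio $2$ comes from Jain's iterative rounding \cite{Jain},
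which works through a long sequence of linear programs, each depending on the
one before.

Given any fixed $\eps>0$, our algorithm returns a subgraph that meets every
requirement exactly and costs at most $4+\eps$ times the minimum. It uses
polylogarithmic time and polynomially many processors, and it succeeds with
high probability. Neither the ratio nor the time depends on the size of the
requirements. To our knowledge, no constant ratio was previously achievable
in polylogarithmic time.

The main combinatorial fact also holds sequentially. For any integer
skew-supermodular requirement on $n$ vertices, and any choice of basic
solutions, buying all edges of value above $1/(4+\eps)$ in each round finishes
in $O(\eps^{-1}\ln n)$ rounds (\S\ref{reduceSec}).

We do not match the sequential ratio of $2$. The algorithm is randomized, and
the exponents in its time and processor bounds are large.

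\subsection{Related Work}

Williamson, Goemans, Mihail, and Vazirani \cite{WGMV} gave a primal-dual
algorithm with ratio $2k$, where $k$ is the largest requirement. Goemans
{\em et al.} \cite{GGPSTW} improved the ratio to $O(\ln k)$. Both algorithms
work in $k$ successive phases. Jain \cite{Jain} proved that every nonzero
basic solution has an edge of value at least $1/2$. Our reduction builds on
his uncrossing and counting arguments. Feldmann, K\"onemann, Pashkovich, and
Sanit\`a \cite{FKPS} replaced his exact linear programming by multiplicative
weights, still with linearly many rounds, and asked whether a constant ratio
can be obtained from a constant number of linear programs. We optimize once,
approximately, but need logarithmically many nearly basic solutions.

Parallel algorithms are known for special cases. Coupette, Montaseri, and
Lenzen \cite{CML} obtain ratio $2+\eps$ for Steiner forest, where the
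requirements are $0$ or $1$. Koh, Weinstein, and Yingchareonthawornchai
\cite{KWY} approximate the linear program when all requirements are equal.
The general positive linear programming algorithms of Luby and Nisan
\cite{LN} and Young \cite{Young} take time polynomial in the logarithm of the
number of constraints, which here is polynomial in $n$.

We borrow several techniques. Boosting a crude dual approximation by
multiplicative weights follows work on flow problems \cite{Sherman,Zuzic}.
The disjoint dual regions in Lemma \ref{augLemma} are a version of isolating
cuts \cite{LP}. The subtree structure in Lemma \ref{hitLemma} has a
counterpart in source location \cite{BBF}. Rounding by a Gaussian walk that
freezes nearly tight constraints is due to Lovett and Meka \cite{LM}, and
mean-preserving random basic solutions are used for network design in
\cite{DKL}. We shape the steps of the walk by the $\ell$-position of convex
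geometry \cite{FT}, which Dadush and Vempala \cite{DV} used in sequential
algorithms.

\subsection{Problem Definitions}

Let $G=(V,E)$ be a multigraph with $n$ vertices, $m$ edges, no isolated
vertices, and non-negative edge costs $c$. Fix $\eps\in(0,1]$. Hidden
constants may depend on $\eps$, and we assume that $m$ is large. For
$S\subseteq V$, let $\chi_S$ be the incidence vector of the edges with exactly
one end in $S$. For a vector $x$ on the edges, let $x[S]=\chi_S\cdot x$.
Write $t^+$ for $\max(t,0)$.

\paragraph{Network Design.}
Each pair $a,b$ has an integer requirement $r(a,b)\ge0$. A set $H\subseteq E$
is {\em feasible} if it contains $r(a,b)$ edge-disjoint $a$--$b$ paths for
every pair. We assume that $E$ is feasible and $\emptyset$ is not. Let $\OPT$
be the minimum cost of a feasible set.

\paragraph{The Relaxation.}
Let $f(S)$ be the largest requirement of a pair separated by $S$, with
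$f(\emptyset)=f(V)=0$. The feasible sets are the integer points of
\[ P_0=\{x\in[0,1]^E : x[S]\ge f(S) \mbox{ for all } S\}. \]

\paragraph{Deficient Sets.}
All our set functions $g$ satisfy $g(S)=g(V\setminus S)$ and
$g(\emptyset)=0$. Such a function is {\em skew-supermodular} if, for all $A$
and $B$,
\begin{equation}\label{skew}
g(A)+g(B)\le g(A\cap B)+g(A\cup B)
\quad\mbox{or}\quad
g(A)+g(B)\le g(A\setminus B)+g(B\setminus A).
\end{equation}
The function $f(S)-u[S]$ is skew-supermodular for every $u\ge0$, whether or
not the requirements are integers \cite{Jain}. Call $S$ {\em deficient} if
$g(S)>0$. Let $\nu(g)$ be the maximum number of disjoint deficient sets. By
symmetry, $\nu(g)\ne1$.

\subsection{Standard Tools}

Rational linear algebra, reachability, and shortest paths are in NC. Maximum
flow and minimum-cost flow are in RNC when the capacities, demands, and costs
have polylogarithmically many bits \cite{MVV,OS}.

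A {\em Gomory-Hu tree} is a tree on $V$ in which the two sides of each edge
$ab$ form a minimum $a$--$b$ cut of the capacitated graph. One can be found
in RNC as follows. Add tiny random capacities between all pairs, so that each
pair has a unique minimum cut \cite{MVV}. These cuts are then exactly the
cuts of the tree, and two vertices are adjacent in the tree when exactly one
of the cuts separates them.

\section{Reduction of Network Design to Nearly Basic Solutions}
\label{reduceSec}

Suppose that the edges in $H$ have been bought, and let $F=E\setminus H$. Let
$g(S)$ be $f(S)$ minus the number of edges of $H$ leaving $S$, and let
\[ P=\{x\in[0,1]^F : x[S]\ge g(S)\mbox{ for all }S\}. \]
This section uses only that $g$ is integer-valued and skew-supermodular.
Fix $x\in P$ and assume $\nu=\nu(g)>0$.

The {\em constraint vectors} are the $\chi_S$, restricted to $F$, and the
unit vectors $1_e$. The {\em slack} of $\chi_S$ is $x[S]-g(S)$, and the slack
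of $1_e$ is $\min(x_e,1-x_e)$. We say that $x$ is {\em $\gamma$-basic} if the
constraint vectors of slack at most $\gamma$ span $\R^F$. Thus the $0$-basic
points are the vertices of $P$.

Let $\theta=1/(4+\eps)$, and let $g'$ be the function that replaces $g$ after
we buy every edge with $x_e>\theta$. We will show that if $x$ is nearly
basic, then $\nu(g')$ is smaller than $\nu$ by a constant factor.

\paragraph{Cut Trees.}
Two sets {\em cross} if they divide $V$ into four non-empty parts. A family
of cuts, no two crossing, is represented by a {\em cut tree}. Its nodes $p$
hold sets $V_p$, possibly empty, that partition $V$, and the two sides of its
edges give the cuts. Deleting a node $p$ divides $V\setminus V_p$ into
{\em branches}, one for each incident tree edge. A set is {\em local at $p$}
if it is a union of branches at $p$ and a subset of $V_p$. Sets local at
different nodes do not cross.

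Given $R\subseteq V$, we can {\em split} the tree edges one at a time, in any
order, orienting each as we split it. For a component $K$ of the unsplit
edges, let $R_K$ consist of the vertices of $R$ held by $K$, together with
every branch attached to $K$ by an edge oriented away from $K$. Initially
$R_K=R$. To split an edge of $K$ with sides $A$ and $V\setminus A$, apply
(\ref{skew}) to $R_K$ and $A$. By symmetry, the second alternative for $A$ is
the first for $V\setminus A$. So name the sides so that the first alternative
holds, and orient the edge toward $A$. The two new components have the sets
$R_K\cap A$ and $R_K\cup A$. Hence at all times
\begin{equation}\label{split}
g(R)+\sum_{S\ \mathrm{split}}g(S)\le\sum_K g(R_K).
\end{equation}

We will round this inequality separately at each node. Define
\[ \psi(t)=\min\left\{1,\frac{(t-\theta)^+}{1-2\theta}\right\}, \]
and note that $\psi(1-t)=1-\psi(t)$.

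\begin{lemma}\label{roundLemma}
Let $N$ be an integer, $t_1,\ldots,t_{k+k'}\in[0,1]$, and $\omega\ge0$.
If $N\le\sum_i t_i-k'\theta+\omega$, then
\[ N\le\sum_i\psi(t_i)+\frac{(k-2)^+}{2+\eps}+2\omega. \]
\end{lemma}
\begin{proof}
Let $j$ be $N$ minus the number of terms exceeding $1-\theta$. Those terms
have $\psi=1$, so we may assume $j\ge1$. The other terms sum to at least
$j+k'\theta-\omega$, and each has $\psi(t)\ge(t-\theta)/(1-2\theta)$. Thus
\[ N-\sum_i\psi(t_i)\le j-\frac{j-k\theta-\omega}{1-2\theta}
   \le\frac{(k-2)\theta+\omega}{1-2\theta}. \]
Finally, $\theta/(1-2\theta)=1/(2+\eps)$.
\end{proof}

A {\em $\Gamma$-certificate} consists of a cut tree whose cuts have slack at
most $\Gamma$, and a set of {\em live} edges that includes every $e\in F$ of
slack more than $\Gamma$. Let $k_p$ be the number of ends of live edges in
$V_p$. The {\em excess} of the certificate is $X=\sum_p(k_p-2)^+$.

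\begin{lemma}[Progress]\label{progressLemma}
If $x$ has a $\Gamma$-certificate of excess $X$, where $\Gamma\le m^{-3}$,
then
\[ \nu(g')\le\frac{\nu}{2}+\bigl(1+O(m^2\Gamma)\bigr)\frac{X}{2(2+\eps)}. \]
\end{lemma}
\begin{proof}
Take $\nu(g')$ disjoint sets that are deficient for $g'$, and hence for $g$.
Call such a set {\em simple} if it does not contain two disjoint
$g$-deficient sets. If $s$ of the sets are simple, then
$s+2(\nu(g')-s)\le\nu$, so $\nu(g')\le(\nu+s)/2$. It remains to bound $s$.

Let $R$ be simple. For each tree edge, at most one side contains a
$g$-deficient subset of $R$. Moving toward such a side as long as possible,
we reach a node none of whose branches contains one. Make this node the root.
Split edges from the root outward, never going past an edge that becomes
oriented away from the root. Let $K$ be the set of nodes joined to the root
by edges oriented toward it. Each remaining component holds a branch $B$, its
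set is $R\cap B$, and $g(R\cap B)\le0$. We call these branches
{\em dropped}.

The {\em out-branches} at $p\in K$ are the branch containing the root, if
any, and the dropped branches attached to $p$. Each split edge gives one
out-branch at one node of $K$. So by (\ref{split}),
\[ g(R)\le\sum_{p\in K}N_p, \qquad\mbox{where}\qquad
   N_p=g(R_p)-\sum_{B\ \mathrm{out\ at}\ p}g(B). \]
The number $N_p$ is an integer, and it is at most
$(\chi_{R_p}-\sum_B\chi_B)\cdot x+O(m\Gamma)$. The non-zero coefficients of
$x_e$ in this expression are:
\begin{itemize}
\item $+1$ if $e$ joins $R\cap V_p$ to $V_p\setminus R$ or to a branch that
is not an out-branch;
\item $-1$ if $e$ joins $R\cap V_p$ to an out-branch;
\item $-2$ if $e$ joins two different out-branches.
\end{itemize}
Let $M_{pe}$ be this coefficient, with $-2$ replaced by $-1$. Let $k_p(R)$ be
the number of ends of live edges in $R\cap V_p$.

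We put the bound on $N_p$ into the form of Lemma \ref{roundLemma}. In terms
of the first two kinds whose edges are not live, round $x_e$ to the nearest
integer and absorb it into $N$. Discard a term of the third kind if
$x_e\le\theta$, and otherwise bound it by $-x_e-\theta$. Write each remaining
$-x_e$ as $(1-x_e)-1$. The lemma gives
\begin{equation}\label{node}
N_p\le\sum_eM_{pe}\psi(x_e)+\frac{(k_p(R)-2)^+}{2+\eps}+O(m\Gamma).
\end{equation}

We claim that $\sum_{p\in K}M_{pe}\le\chi_R(e)$. An edge $e$ has at most one
positive coefficient, and has none unless it has an end in $R$. So we need
only consider an edge with both ends in $R$ and $M_{pe}=1$. It runs from
$V_p$ into the subtree of a child of $p$ that belongs to $K$. Its lower end
is either held by a node $p'\in K$ strictly below $p$, or lies in a dropped
branch attached to such a node $p'$. In both cases $M_{p'e}=-1$. This proves
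the claim.

Since $\psi\le1$ and $\psi(x_e)=0$ on edges that are not bought, summing
(\ref{node}) yields
\[ 1\le g'(R)\le\sum_p\frac{(k_p(R)-2)^+}{2+\eps}+O(m^2\Gamma). \]
The simple sets are disjoint, so $\sum_R(k_p(R)-2)^+\le(k_p-2)^+$. Hence
$s\,(1-O(m^2\Gamma))\le X/(2+\eps)$.
\end{proof}

For a vertex of $P$, a certificate of small excess follows from Jain's
uncrossing. For a nearly basic point more care is needed, because uncrossing
one set at a time can multiply the slack at each step. We use a counting
argument to add many sets at once.

\begin{lemma}[Approximate Uncrossing]\label{uncrossLemma}
If $x$ is $\gamma$-basic, it has a $\gamma\,m^{O(\ln m)}$-certificate of
excess at most $(2+\eps/2)\nu$.
\end{lemma}
\begin{proof}
A {\em frame} is a linearly independent family of constraint vectors whose
cuts are deficient and do not cross. Let $W$ be its span, let
$q=|F|-\dim W$, and let $\Gamma\ge\gamma$ bound its slacks. Its cut tree has
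at most $\nu$ leaves. So at most $\nu-2$ nodes have degree three or more, and
their degrees total at most $3\nu$.

{\em A frame gives an $O(m\Gamma)$-certificate of excess at most $2q+2\nu$.}
Choose a root, and call a non-root node {\em plain} if it has at most one
child. The vector of a plain node $p$ is $\chi_S-\chi_{S'}$, where $S$ and
$S'$ are held by the subtrees of $p$ and of its child ($S'=\emptyset$ at a
leaf). This vector is $\pm1$ on the edges leaving $V_p$ and zero elsewhere.
Its product with $x$ is within $2\Gamma$ of an integer. The vectors of the
plain nodes and the unit vectors of the frame are together independent.

Declare dead the edges whose unit vectors are in the frame, and declare the
rest live. While some plain node has $k_p=1$, {\em peel} that node and
declare its live edge dead. The distance of this edge's value from an integer
is at most $2\Gamma$ plus the distances for the edges already dead at $p$.
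A peeled edge passes its error to at most one later node, so all the errors
are $O(m\Gamma)$. By induction, the unit vectors of the dead edges are
spanned by the unit vectors of the frame and the vectors of the peeled nodes.
In particular they lie in $W$. By independence, no unpeeled plain node has
$k_p=0$, so each has $k_p\ge2$.

Each peeling removes one node and one edge, so $\sum(k_p-2)$ over the
unpeeled nodes keeps its initial value $2q-2$. Fewer than $\nu$ nodes are not
plain. Hence $X\le2q+2\nu$.

{\em If $q>\eps\nu/4$, there is a frame with $q$ halved and slacks at most
$m^{O(1)}\Gamma$.} Choose constraint vectors $a_1,\ldots,a_q$ of slack at
most $\gamma$ that are independent modulo $W$. Let $J$ be an integer to be
fixed. For $y\in\{1,\ldots,J\}^q$, consider the multiset with $y_i$ copies of
$a_i$.

If $A',B'$ are the sets that (\ref{skew}) provides for $A,B$, then
$\chi_A+\chi_B$ equals $\chi_{A'}+\chi_{B'}$ plus a sum of unit vectors, and
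this exchange does not increase the total slack. For each cut in the
multiset, add a copy of every cut of the tree and split all the tree edges.
This leaves only local sets and unit vectors. Then exchange crossing pairs
until none remain. The sets stay local, and the process ends because
$\sum_S|S|\,|V\setminus S|$ decreases. We obtain constraint vectors of slack
$O(Jm^2\Gamma)$ whose cuts cross neither each other nor the tree. Their span
$W_y$ in $\R^F/W$ contains $\sum_iy_ia_i$.

Suppose that $\dim W_y\le q/2$ for every $y$. We count the possible spaces
$W_y$. Modulo $W$, the vector of a set local at $p$ is determined by which
branches and live ends at $p$ the set contains. Call $p$ small if its degree
and $k_p$ are both at most two. The vector of a set local at a small node is
congruent to a signed sum of at most two unit vectors, so there are $O(m^2)$
possibilities for it. The other nodes have $O(q+\nu)$ branches and live ends
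in total. A non-crossing family on $i$ items can be chosen in
$2^{O(i\ln i)}$ ways, so there are $m^{O(q+\nu)}$ possibilities for the
families at all of these nodes. Those families, and at most $q$ further
vectors each having $O(m^2)$ possibilities, determine $W_y$.

Thus $m^{O(q+\nu)}$ subspaces of dimension at most $q/2$ cover a grid of
$J^q$ points. Each subspace contains at most $J^{q/2}$ of the points. Since
$\nu=O(q)$, this is impossible for a suitable $J=m^{O(1)}$.

So take $y$ with $\dim W_y>q/2$, and add its vectors to the frame. A
non-deficient cut has $x[S]$ at most its slack, so we may replace it by the
unit vectors of its edges. A maximal independent subfamily is the new frame.

Starting from the empty frame, $O(\ln m)$ such steps give $q\le\eps\nu/4$.
\end{proof}

\begin{lemma}[Reduction]\label{reduceLemma}
There is $\gamma_0=\exp(-\Theta(\ln^2m))$ such that, if $x$ is
$\gamma_0$-basic, then $\nu(g')\le(1-\eps/13)\,\nu(g)$.
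\end{lemma}
\begin{proof}
Combine Lemmas \ref{progressLemma} and \ref{uncrossLemma}, using
$(2+\eps/2)/(2+\eps)\le1-\eps/6$.
\end{proof}

Since $\nu\le n$, no deficient set survives $\lceil13\eps^{-1}\ln n\rceil$
rounds. At exact vertices all the error terms vanish, and this bound holds
for every $m$ and every $\eps\in(0,1]$.

\section{The Algorithm}
\label{algSec}

Two tasks remain. We must find one cheap point of $P_0$, and in each round we
must make the current point $\gamma_0$-basic without raising its expected
cost. For the second task we move $x$ at random inside a subspace $U$. To
{\em freeze} a constraint vector is to restrict $U$ to the directions
orthogonal to it, so that its slack no longer changes.

\begin{tabbing}
999\=\quad\=\quad\=\kill
{\sc Network}$(G,c,r,\eps)$ \ --- \ {\it Returns a feasible set of edges.}\\
1\>find $x\in P_0$ of cost $(1+O(\eps))\OPT$ (\S\ref{lpSec});
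   $H\leftarrow\emptyset$; $F\leftarrow E$\\
2\>{\bf while} $H$ is not feasible {\bf do}\\
3\>\>$U\leftarrow\R^F$; freeze the nearly tight constraints
   (Lemma \ref{freezeLemma})\\
4\>\>{\bf while} $U\ne\{0\}$ {\bf do}\\
5\>\>\>add to $x$ a random step in $U$ of mean zero (\S\ref{walkSec})\\
6\>\>\>freeze the nearly tight constraints\\
7\>\>{\bf for} $e\in F$ with $x_e>1/(4+\eps)$ {\bf par-do} move $e$ from $F$
   to $H$\\
8\>{\bf return} $H$
\end{tabbing}
After line 7, the restriction of $x$ to the new $F$ lies in the new $P$.

\subsection{Finding a Cheap Fractional Solution}
\label{lpSec}

Let $c_0$ be the least value such that the edges of cost at most $c_0$ are
feasible. If $c_0=0$, these edges are optimal. Otherwise
$c_0\le\OPT\le mc_0$. Discard the edges costing more than $mc_0$, round the
other costs up to positive multiples of $\eps c_0/m$, and rescale. At the
price of a factor $1+\eps$, the costs are now positive integers bounded by a
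polynomial in $m$.

In the next two lemmas $u\ge0$ is a vector of capacities, the requirements
may be fractional, and deficiency refers to $g(S)=f(S)-u[S]$.

\begin{lemma}\label{hitLemma}
In RNC one can find a set $T$ of at most $\nu(g)$ vertices that meets every
deficient set.
\end{lemma}
\begin{proof}
We first show that a minimal deficient set $R$ is connected in a Gomory-Hu
tree for $u$. Choose $a\in R$ and $b\notin R$ with $r(a,b)>u[R]$. If $R$ is
disconnected, some tree edge leaves the component of $R$ containing $a$ and
has a far side $C$ that meets $R$. The set $C\setminus R$ separates the ends
of this edge, so $u[C\setminus R]\ge u[C]$. Since
$u[R]+u[C]\ge u[R\setminus C]+u[C\setminus R]$, the smaller set
$R\setminus C$ is deficient, a contradiction.

Root the tree and work upward. Let $A_v$ consist of $v$ and the descendants
not cut off from $v$ by earlier members of $T$. Put $v$ in $T$ if $A_v$
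contains a deficient set. A minimal deficient set missed by $T$ would lie in
$A_v$ for its top vertex $v$, which is impossible. The sets $A_t$, $t\in T$,
are disjoint, so $|T|\le\nu(g)$.

Each test takes one minimum cut per pair. To parallelize the order, process
the heavy paths of the tree in $O(\ln n)$ batches. On a path, the next vertex
chosen depends only on the previous one. Compute all these successors at once
and use pointer jumping.
\end{proof}

The deficient sets that meet $T$ in one given vertex may belong to many
different pairs. The next lemma captures them all by a single flow problem.
For $b\in\R^V$, write $b(S)=\sum_{v\in S}b(v)$.

\begin{lemma}[One Commodity]\label{oneLemma}
Suppose that every deficient set separates $t$ from $\bar t$. In RNC one can
find $b\in\R^V$ with $b(V)=0$ such that $|b(S)|\le\max(f(S),u[S])$ for all
$S$, and $b(S)=f(S)$ for every deficient $S$ containing $t$.
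\end{lemma}
\begin{proof}
Let $\hat f(S)=\max(f(S),u[S])$. Let $t=v_0,\ldots,v_q=\bar t$ be the path in
a Gomory-Hu tree. Let $C_j$ be the side of the edge $v_{j-1}v_j$ containing
$t$, and put $\lambda_j=u[C_j]$ and $w_j=\hat f(C_j)$. Define
\[ b=\sum_jw_j\,(1_{v_{j-1}}-1_{v_j}). \]

For $i<i'$, call $(v_i,v_{i'})$ a {\em $w$-span} if every set separating the
two vertices has $\hat f\ge w$. The span {\em covers} the indices $j$ with
$i<j\le i'$, and each of these has $w_j\ge w$.

Consider a pair with requirement $r$ and its tree path. The cut of an edge on
this path but off the $t$--$\bar t$ path is not deficient, so it has capacity
at least $r$. Hence a set of capacity less than $r$ separates the pair if and
only if it separates the two ends of the subpath shared with the
$t$--$\bar t$ path. (If no edge is shared, it cannot separate the pair.)
These two ends form an $r$-span. It follows that each $j$ is covered by a
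$w_j$-span, namely $(v_{j-1},v_j)$ if $w_j=\lambda_j$. It also follows that
each deficient $S$ separates an $f(S)$-span.

Fix $S$, and let $j_1<\cdots<j_k$ be the indices of the path edges whose ends
$S$ separates. Then $b(S)$ is the alternating sum of the $w_{j_l}$, beginning
with a plus sign if $t\in S$. For $k\le1$ the lemma follows from the previous
paragraph, so let $k\ge2$.

The cuts $C_{j_2},\ldots,C_{j_{k-1}}$ divide $V$ into $k-1$ slabs. Let the
{\em run} $X_l$ be the part of the $l$th slab on the same side of $S$ as
$v_{j_l}$. Its path vertices are exactly the $v_i$ with
$j_l\le i<j_{l+1}$. So $X_l$ is not deficient, and
$u[X_l]\ge\max(\lambda_{j_l},\lambda_{j_{l+1}})$. Also
\[ u[S]+\sum_{l=2}^{k-1}\lambda_{j_l}\ \ge\ \sum_{l=1}^{k-1}u[X_l]. \]
To see this, note that an edge within a slab counts equally on both sides.
Any other edge counts at most twice on the right, and if it joins consecutive
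runs then it leaves $S$.

Call $X_l$ {\em flat} if $u[X_l]<w=\max(w_{j_l},w_{j_{l+1}})$. A flat run
separates no $w$-span, so a $w$-span covering one of $j_l,j_{l+1}$ covers
both. In particular $w_{j_l}=w_{j_{l+1}}$.

Fix any $l_0$. For $l\ne l_0$, call the indices $j_l,j_{l+1}$ near and far
according to their distance from $X_{l_0}$. Whether or not $X_l$ is flat,
$u[X_l]-\lambda_{\rm near}\ge(w_{\rm far}-w_{\rm near})^+$. Therefore
\begin{equation}\label{runs}
u[S]\ge u[X_{l_0}]+\sum_{l\ne l_0}(w_{\rm far}-w_{\rm near})^+.
\end{equation}

Suppose that some run $X_{l_0}$ is not flat. In the alternating sum for
$|b(S)|$, the positive term at an end of $X_{l_0}$ is at most $u[X_{l_0}]$.
Pair every other positive term with its neighbor toward $X_{l_0}$. Then
(\ref{runs}) gives $|b(S)|\le u[S]$.

Suppose instead that all runs are flat. Then all the $w_{j_l}$ have one value
$w$, and one $w$-span covers all the $j_l$. If $k$ is even, $b(S)=0$. If $k$
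is odd, $S$ separates that span, and $|b(S)|=w\le\hat f(S)$.

Finally, let $S$ be deficient and contain $t$, so that $k$ is odd. By
(\ref{runs}), every run has $u[X_l]\le u[S]<f(S)$. Take an $f(S)$-span
separated by $S$. No run contains both its ends, and no run separates them,
so no run contains either. The span therefore covers every $j_l$. Thus all
$w_{j_l}\ge f(S)$, all runs are flat, and $b(S)=w\ge f(S)$.
\end{proof}

\begin{lemma}[Augment or Separate]\label{augLemma}
There is $\alpha=\ln^{O(1)}m$ with the following property. Given
$u\in[0,1]^E$ and $\Lambda>0$, in RNC one can find either
\begin{enumerate}
\item[(i)] a point $u'\in P_0$ with
$c\cdot u'\le c\cdot u+\alpha\Lambda+\eps$, or
\item[(ii)] a vector $a$ with $0\le a\le2c$ and $a\cdot(y-u)\ge\Lambda$ for
all $y\in P_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
We raise $u$ in polylogarithmically many {\em steps}. Each step either costs
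at most $8\Lambda$ or gives (ii) for the current $u$, and hence for the
original $u$. It suffices to show how to halve an upper bound $\Delta$ on
$\max_S(f(S)-u[S])$. Once $\Delta\le\eps/\sum_ec_e$, adding $\Delta$ to every
coordinate and truncating at $1$ gives (i).

\medskip\noindent{\em Stages.}
Let $N=\Theta(\ln n)$ be a power of two with $N\ge6(1+\log_2n)$, and let
$\eta=\Delta/N$. In stage $i=0,\ldots,\lfloor\log_2n\rfloor$, let $g$ be the
deficiency with respect to the current $u$ and the requirements
$(r-3\eta i)^+$. At the start of the stage compute $T$ by Lemma
\ref{hitLemma}. For $Y\subseteq T$ define
\[ \phi(Y)=\max\{g(S):S\cap T=Y\}. \]
This function satisfies (\ref{skew}), it is at most $\Delta$, and
$\phi(\emptyset)=0$. Each value can be computed by minimum cuts. Call
$t\in T$ {\em active} if $\phi(t)>3\eta$.

The stage ends when no vertex is active. Every deficient set of the next
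stage then contains two vertices of $T$, so the next $T$ is at most half as
large. After the last stage, the true deficiency is therefore at most
$3\eta(1+\log_2n)\le\Delta/2$.

\medskip\noindent{\em Conflicts.}
Say that active vertices $t,t'$ {\em conflict} if
$\phi(\{t,t'\})\ge\max(\phi(t),\phi(t'))+\eta$. If $t\in Y$ conflicts with
$t'\notin Y$, then (\ref{skew}) shows that $\phi(Y\cup\{t'\})$ or
$\phi(Y\setminus\{t\})$ is at least $\phi(Y)+\eta$. In a subgraph of the
conflict graph with minimum degree above $N$, we could start from a single
vertex and apply this $N$ times, reaching $\phi>\Delta$. So there is no such
subgraph, and the average degree is at most $2N$.

Order the active vertices at random and keep those that precede all their
neighbors. Taking the best of many trials gives a conflict-free set $I$
containing an $\Omega(1/N)$ fraction of the active vertices.

\medskip\noindent{\em The primal step.}
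Let $\rho=8\Lambda/(\eta|I|)$. For each $t\in I$ in parallel, minimize
$c\cdot z+\rho k$ over $0\le z\le1-u$ and $k\ge0$, subject to
\begin{equation}\label{local}
z[S]+k\ge g(S)-\phi(t)+\eta\qquad\mbox{whenever } S\cap T=\{t\}.
\end{equation}
This is a minimum-cost flow problem. Contract $T\setminus\{t\}$ to a vertex
$\bar t$, and take supplies $b$ from Lemma \ref{oneLemma}. Give edge $e$ free
capacity $u_e$ and further capacity $1-u_e$ at price $c_e$. Add an arc from
$t$ to $\bar t$ with free capacity $\phi(t)-\eta$ and unlimited further
capacity at price $\rho$. Add a free unlimited arc from $\bar t$ to $t$.
Since $\phi(t)>\eta$, the cut conditions for this network are equivalent to
(\ref{local}).

Let $(z^t,k^t)$ be the optimum. It costs at most $\rho\eta$, because
$(0,\eta)$ is feasible. If $k^t<\eta/2$ for at least half of $I$, raise $u$
by the coordinatewise maximum of the $z^t$. This costs at most $8\Lambda$ and
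lowers $\phi(t)$ by at least $\eta/2$ for half of $I$. The sum of $\phi(t)$
over the active vertices thus falls by a factor $1-\Omega(1/N^2)$. So a stage
has $O(N^2\ln n)$ steps.

\medskip\noindent{\em The dual step.}
Otherwise the set $I'$ of $t\in I$ with $k^t\ge\eta/2$ is at least half of
$I$. For $t\in I'$, consider potentials $\pi:V\to[0,\rho]$ that equal $\rho$
at $t$ and $0$ on the rest of $T$. Let $S_h=\{v:\pi(v)>h\}$, and let $\pi_e$
be the absolute difference of $\pi$ across $e$. Define
\[ D_t(\pi)=\int_0^\rho\bigl(g(S_h)-\phi(t)+\eta\bigr)\,dh
            -\sum_e(1-u_e)(\pi_e-c_e)^+. \]
Integrating (\ref{local}) gives $D_t(\pi)\le c\cdot z^t+\rho k^t$. When
equality holds, every $S_h$ with $0\le h<\rho$ is tight in (\ref{local}), and
$z^t_e=1-u_e$ wherever $\pi_e>c_e$.

Equality is attained. Since $k^t>0$, an optimal dual potential for the flow
problem drops by $\rho$ from $t$ to $\bar t$. Level sets that do not separate
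$t$ from $\bar t$ have $b(S)\le u[S]$, so the potential may be clipped to
$[0,\rho]$. By complementary slackness its remaining level sets have
$b(S)>u[S]$. They are therefore deficient, and on them $b(S)-u[S]=g(S)$, so
the dual objective equals $D_t$. Conversely, the level sets of any maximizer
of $D_t$ are deficient, so it is an optimal dual potential. The maximizers
thus solve a system of difference constraints, and the least one, $\pi^t$,
can be found by shortest paths.

We claim that $\pi^t+\pi^{t'}\le\rho$ for distinct $t,t'\in I'$. Let $A$ be
the level set of $\pi^t$ at $h$, and let $B$ be that of $\pi^{t'}$ at
$\rho-h$. Then $g(A)\ge\phi(t)-\eta$, $g(B)\ge\phi(t')-\eta$, and
$g(A\cap B)\le0$. The first alternative of (\ref{skew}) would make $t$ and
$t'$ conflict, so the second holds. Now replace the two potentials by
\[ \min(\pi^t,\rho-\pi^{t'})\qquad\mbox{and}\qquad
   \rho-\max(\pi^t,\rho-\pi^{t'}). \]
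For almost every $h$, this replaces $A,B$ by $A\setminus B,B\setminus A$, so
the sum of the integrals does not decrease. The sum of the edge penalties
does not increase, because a convex function of a difference is submodular.
Both new potentials are therefore maximizers, and the claim follows from the
minimality of $\pi^t$.

Hence the potentials $\tilde\pi^t=(\pi^t-\rho/2)^+$ have disjoint supports.
For $y\in P_0$, each level set of $\pi^t$ satisfies
$(y-u)[S_h]\ge g(S_h)\ge z^t[S_h]+\eta/2$. Integrating over $h\ge\rho/2$
gives
\[ \sum_e\tilde\pi^t_e\,(y_e-u_e-z^t_e)\ge\rho\eta/4. \]
A term with $\tilde\pi^t_e>c_e$ has $u_e+z^t_e=1$, so it is not positive.
Let $a^t_e=\tilde\pi^t_e$ if this is at most $c_e$, and $a^t_e=0$ otherwise.
Then $a^t\cdot(y-u)\ge\rho\eta/4$. Each edge touches at most two of the
supports, so $a=\sum_{t\in I'}a^t$ satisfies (ii).
\end{proof}

\begin{lemma}\label{lpLemma}
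In RNC one can find $x\in P_0$ with $c\cdot x\le(1+O(\eps))\OPT$.
\end{lemma}
\begin{proof}
Try in parallel all powers $Z$ of $1+\eps$ in the polynomial range of $\OPT$,
and consider the one with $\OPT\le Z<(1+\eps)\OPT$. Run the
multiplicative-weights method with one expert per edge. Over $K$ iterations
with gains in $[0,2]$, its average regret is $O(\sqrt{\ln m/K})$ \cite{AHK}.

Given the current distribution $p$, put $x_e=Zp_e/c_e$. Apply Lemma
\ref{augLemma} with $u=\min(x,1)$ and $\Lambda=\eps Z/\alpha$. In case (i) we
are done. In case (ii), set $a_e=0$ wherever $u_e=1$. Then
$a\cdot(y-x)\ge\Lambda$ for all $y\in P_0$. Give expert $e$ the gain
$a_e/c_e$.

Some $y\in P_0$ has $c\cdot y\le Z$. For this $y$, the regret bound says that
the average of $a\cdot(y-x)$ is $O(Z\sqrt{\ln m/K})$. So case (i) occurs
within $O(\alpha^2\ln m)$ iterations.
\end{proof}

\subsection{Choosing a Random Step}
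\label{walkSec}

We return to the notation of \S\ref{reduceSec}. Let $\gamma=\gamma_0/m^2$ and
$L=\ln(1/\gamma)=\Theta(\ln^2m)$. The {\em network of $x$} has capacity $1$
on the edges of $H$ and capacity $x_e$ on each $e\in F$.

\begin{lemma}\label{freezeLemma}
In RNC one can find constraint vectors of slack $O(m\gamma)$ that span all
constraint vectors of slack at most $\gamma$.
\end{lemma}
\begin{proof}
Take the unit vectors of slack at most $\gamma$. For each pair $a,b$, find a
flow of value $r(a,b)$ in the network of $x$, and keep the residual arcs of
capacity more than $\gamma$. Call $S$ {\em closed} if it contains $a$ but not
$b$ and no kept arc leaves it. The residual capacity leaving an $a$--$b$ cut
is its capacity minus $r(a,b)$. So closed sets have slack at most $m\gamma$,
and a cut of slack at most $\gamma$ is closed for the pair that determines
$f(S)$.

The closed sets of a pair form a lattice. An edge with $x_e>\gamma$ has a
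kept arc, so it cannot join $A\setminus B$ to $B\setminus A$ for closed
$A,B$. Thus $\chi_{A\cup B}=\chi_A+\chi_B-\chi_{A\cap B}$ modulo the chosen
unit vectors. By induction on size, it suffices to take, for each vertex $v$,
the smallest closed set containing $v$, if there is one.
\end{proof}

Lines 3 and 6 freeze these vectors. So $x$ is $\gamma_0$-basic when
$U=\{0\}$. Before then, every constraint that is not constant on $x+U$ has
slack more than $\gamma$. Let $d=\dim U$.

\paragraph{Lifts.}
Let $\beta=\gamma/m$. A {\em lift} of $y\in x+U$ is a vector obtained as
follows. For each pair $a,b$ choose a signed flow of value $r(a,b)$, without
regard to capacities. For each pair and edge, list the two numbers
$(\mbox{capacity in the network of }y)+\beta\pm(\mbox{flow})$. For each
$e\in F$, also list $1-y_e+\beta$. A lift has polynomially many entries. Let
$D(v)$ be the set of differences between a lift of $x+v$ and a lift of $x$.
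The pairs $(v,w)$ with $w\in D(v)$ form a linear space.

If $x+v\in P$, then it has a lift with entries in $[\beta,3]$. Conversely, if
$x+v$ has a non-negative lift, then it violates no constraint by more than
$\gamma$, so $x+v/2\in P$. Let $Q$ be the convex set of $v\in U$ such that
$x+v$ has a non-negative lift, and let $\|v\|=\inf\{t>0:v\in tQ\}$. This
gauge need not be symmetric. Writing $|v|$ for the Euclidean length, we have
\begin{equation}\label{gauge}
\frac{|v|}{2m}\le\|v\|\le\frac{m|v|}{\gamma},
\qquad
\|v\|=\min_{w\in D(v)}\max_j\frac{-w_j}{s_j}
\quad\mbox{for every positive lift $s$ of $x$.}
\end{equation}
The gauge can be evaluated by maximum flows and binary search.

\paragraph{The Step.}
Let $\xi$ be a standard Gaussian vector in $U$. For a linear map $B:U\to U$
define
\[ \ell(B)=\E\|B\xi\|,\qquad \vol(B)=|\det B|^{1/d}/\ell(B),\qquad
   \vol^*=\sup_B\vol(B). \]
If $C$ has operator norm at most $1$, then $\ell(BC)\le\ell(B)$, because $C$
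is an average of orthogonal maps.

Given $B$ with $\ell(B)=1$, call $\xi$ {\em good} if $\|B\xi\|$ and
$\|-B\xi\|$ are both at most $100$. This has probability at least $0.98$.
The {\em step} is $v(\xi)=B\xi/200$ if $\xi$ is good, and $v(\xi)=0$
otherwise. It has mean zero, and $x+v(\xi)\in P$. Line 5 takes this step,
with the $B$ of Lemma \ref{shapeLemma} below.

We will use that $\E[\xi\xi^T1_{\cal G}]\succeq I/2$ for every event
$\cal G$ of probability at least $0.95$, by Cauchy-Schwarz. We also need the
following form of the Gaussian level-one inequality. It converts lifts that
depend arbitrarily on $\xi$ into lifts that depend linearly on it.

\begin{lemma}\label{linearLemma}
Let $\xi,v,s$ be jointly distributed, where $s$ is a lift of $x+v$. Let
$\cal G$ be an event with $\E[\xi1_{\cal G}]=0$. Suppose that
$\E[s_j1_{\cal G}]\le\mu_j$, and that $0\le s_j\le K\mu_j$ on $\cal G$, where
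$K\ge2$ and $\mu_j>0$. Let $M=\E[v\xi^T1_{\cal G}]$. Then there is a linear
map $h\mapsto w(h)\in D(Mh)$ such that
\[ \E\max_j\,(w_j(h)/\mu_j)^2=O(\ln K\ln m) \]
for every centered Gaussian $h$ with covariance at most $I$.
\end{lemma}
\begin{proof}
Take $w(h)=\E[s\,\langle\xi,h\rangle1_{\cal G}]$. It lies in $D(Mh)$ by
linearity, since the weights have mean zero. For a unit vector $h$ and any
$t\ge0$,
\[ w_j(h)\le t\mu_j+K\mu_j\,\E(\langle\xi,h\rangle-t)^+. \]
With $t=\sqrt{2\ln K}$, this shows that the linear form $w_j$ has length
$O(\mu_j\sqrt{\ln K})$. Now use the bound on the maximum of polynomially many
Gaussians.
\end{proof}

\begin{lemma}[Shaping the Step]\label{shapeLemma}
In RNC one can find $B$ with $\ell(B)=1$ and $\vol(B)\ge\vol^*/(3L^2)$.
\end{lemma}
\begin{proof}
Start with $B=I/\ell(I)$. In each pass, maximize
\[ J(A)=\frac{\tr(A-I)}{4d}-(\ell(BA)-1) \]
over symmetric $A$ with $I\preceq A\preceq2I$, and estimate the value found,
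both to within $L^{-2}$. If the estimate is at least $2L^{-2}$, replace $B$
by $BA/\ell(BA)$. Otherwise stop; in that case $\max J\le4L^{-2}$.

Since $\ln\det A\ge\tr(A-I)/2$, a pass raises $\ln\vol(B)$ by at least
$2J(A)+\ln\ell(BA)$. Also $\ell(BA)\ge1$. By (\ref{gauge}), the total
increase is $O(L)$. So there are $O(L^3)$ passes, the scaling factors
$\ell(BA)$ have product $e^{O(L)}$, and all singular values of $B$ stay above
$e^{-O(L)}$.

Suppose that $\vol(B)<\vol^*/(3L^2)$. Choose $B^*$ with $\ell(B^*)=1$ and
$\vol(B^*)\ge eL^2\vol(B)$. After an orthogonal change on the right,
$B^*=BA^*$ with $A^*$ positive definite. The eigenvalues of $A^*$ are at most
$e^{O(L)}$, and their geometric mean is at least $eL^2$. So an $\Omega(1/L)$
fraction of them exceed $L^2$. Take $A=I+\min(A^*/L^2,I)$, where the minimum
is applied to the eigenvalues. Then $\ell(BA)\le1+L^{-2}$ and
$J(A)=\Omega(1/L)$. So the procedure does not stop.

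It remains to implement a pass. We do so by smoothing the gauge. For each
$\xi$, maximum flows give a lift $s(\xi)$ of $x+v(\xi)$ with entries in
$[\beta,3]$. Let $\bar s$ be the average of $(s(\xi)+s(-\xi))/2$ over
polynomially many samples. This is a positive lift of $x$. With
$\tau=L^{-3}$, define
\[ N(v)=\min_{w\in D(v)}\ \tau\ln\sum_j\exp\frac{-w_j}{\tau\bar s_j}. \]
This function is convex, and by (\ref{gauge}) it is within
$O(\tau\ln m)=o(L^{-2})$ of $\|v\|$. Adding $\pm w'$ to the minimizer shows
that, for every $w'\in D(v')$,
\begin{equation}\label{smooth}
N(v+v')+N(v-v')-2N(v)\le\tau^{-1}\max_j\,(w'_j/\bar s_j)^2.
\end{equation}

To bound the right side, let $K$ be $200$ times the number of entries of a
lift. Choose $q_j$ with $\Pr[s_j>q_j]\le1/K\le\Pr[s_j\ge q_j]$, and let
$\mu_j=\E\min(s_j,q_j)$, so that $\mu_j\ge q_j/K$. By a Chernoff bound,
$\bar s\ge\mu/2$ with high probability. Let $\cal G$ be the event that $\xi$
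is good and $s_j(\pm\xi)\le q_j$ for all $j$. It is symmetric and has
probability at least $0.95$. Lemma \ref{linearLemma} applies with
$M=B\Sigma/200$, where $\Sigma\succeq I/2$. Given a matrix $C$, use it with
$h=200\,\Sigma^{-1}C\xi$, for which $Mh=BC\xi$. By (\ref{smooth}), the second
difference of $A\mapsto\E N(BA\xi)$ in direction $C$ is $O(L^4)$ times the
squared operator norm of $C$.

Thus, up to an error $o(L^{-2})$, the objective $J$ is concave with curvature
$O(L^4)$ on its domain. After $k$ iterations the Frank-Wolfe method has error
$O(\mbox{curvature}/k)$, plus the error in its linear subproblems
\cite{Jaggi}. So $O(L^6)$ iterations suffice. A linear subproblem asks for
the projection onto the positive eigenspace of the gradient $Y$. This is
approximated in objective value by $(I+e^{-kY})^{-1}$ for a polynomially
large $k$, which can be computed in NC.

By smoothness, gradients can be obtained from values of inverse-polynomial
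accuracy by finite differences. Values are obtained by sampling; the variance
is polynomially bounded because $\ell(B)=1$ implies $\|Bh\|=O(m|h|)$.
Finally, evaluating $N(v)$ is a circulation problem with separable convex
costs, one for each pair. After division by $\exp(\|v\|/\tau)$, the optimal
sum of exponentials lies between $1$ and a polynomial. So polynomially many
linear pieces approximate each cost well enough, and the problem becomes a
minimum-cost flow.
\end{proof}

\section{Complexity Analysis}
\label{analysisSec}

We can now state and prove the result.

\medskip\noindent
{\bf Main Theorem}\ \ {\it For every fixed $\eps>0$, survivable network
design with arbitrary costs and requirements can be approximated within a
factor $4+\eps$, with high probability, in polylogarithmic time using
polynomially many processors.}
\medskip

Lemma \ref{reduceLemma} bounds the outer loop. For the inner loop we need a
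potential that measures how much randomness can still be added to $x$. Let
${\cal M}$ be the set of positive semidefinite matrices of the form
$\E[(X-x)\xi^T]$. Here $\xi$ is a standard Gaussian vector in $U$, and $X$ is
any jointly distributed point of $P\cap(x+U)$ with mean $x$. With
$\zeta=\gamma/m^2$, define
\[ \Psi=\sup_{M\in{\cal M}}\ \ln\det(I+M/\zeta). \]
Then $0\le\Psi=O(dL)$.

\begin{lemma}\label{potentialLemma}
Let $\Psi$ and $\Psi'$ be the potential before and after an iteration of the
inner loop. Then $\E\Psi'\le\Psi-\Omega(d/L^6)$.
\end{lemma}
\begin{proof}
Let $\Phi=\zeta e^{\Psi/d}=\sup_{M\in{\cal M}}\det(\zeta I+M)^{1/d}$. We
first compare $\Phi$ with the step. Given $M\in{\cal M}$, choose lifts $s$ of
the corresponding $X$ with entries in $[\beta,3]$. Then $\mu=\E s$ is a
positive lift of $x$. Lemma \ref{linearLemma} with $K=3/\beta$, together with
(\ref{gauge}), gives $\ell(M)=O(L)$. Also $\ell(\zeta I)\le1$. Hence
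$\Phi=O(L)\vol^*$.

The step $v$ satisfies $\E[v\xi^T]=B\Sigma/200$ with $\Sigma\succeq I/2$.
Let $\xi_1$ be an orthogonal image of $\xi$ such that $M_1=\E[v\xi_1^T]$ is
positive semidefinite. By Lemma \ref{shapeLemma},
\[ \det(M_1)^{1/d}\ge\sigma\Phi
   \qquad\mbox{for some $\sigma\in(0,1)$ with $\sigma=\Omega(L^{-3})$.} \]

For each outcome of the iteration, choose $(X,\xi_2)$ whose matrix $M'$ comes
arbitrarily close to attaining $\Psi'$. Extend $\xi_2$ from the new subspace
to $U$ by independent Gaussian coordinates, which extends $M'$ by zero.
Overall, $X$ has mean $x$, and $\xi_2$ is independent of $\xi_1$. So
$\sigma\xi_1+\sqrt{1-\sigma^2}\,\xi_2$ is a standard Gaussian vector.
Pairing it with $X$ shows that
\[ \sigma M_1+\sqrt{1-\sigma^2}\ \E M'\in{\cal M}. \]
By Minkowski's determinant inequality,
\[ \Phi\ge\sigma^2\Phi+\sqrt{1-\sigma^2}\,\det(\zeta I+\E M')^{1/d}. \]
Therefore $\det(\zeta I+\E M')^{1/d}\le\sqrt{1-\sigma^2}\,\Phi$. Since
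$\ln\det$ is concave, $\E\Psi'\le\Psi-d\sigma^2/2$.
\end{proof}

\paragraph{Time.}
By Lemma \ref{potentialLemma}, each iteration multiplies the expected
potential by $1-\Omega(L^{-7})$. The lemma also shows that
$\Psi=\Omega(L^{-6})$ whenever $d\ge1$. So with high probability the inner
loop ends within $O(L^7\ln m)$ iterations. By Lemma \ref{reduceLemma}, the
outer loop runs $O(\ln n)$ times. Every line takes polylogarithmic time by
Lemmas \ref{lpLemma}, \ref{freezeLemma}, and \ref{shapeLemma}. We abandon a
run that exceeds these bounds. The total probability of this, or of a failed
subroutine, can be made smaller than $1/m$.

\paragraph{Processors.}
Each parallel step consists of polynomially many flow, shortest-path, or
matrix computations, each of polynomial size.

\paragraph{Cost.}
Consider $c(H)/(4+\eps)+\sum_{e\in F}c_ex_e$. Line 5 preserves its
expectation, and line 7 does not increase it. So the expected cost of $H$ is
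at most $(4+\eps)(1+O(\eps))\OPT$. By Markov's inequality, a run returns a
feasible set of cost $(4+O(\eps))\OPT$ with probability at least
$\eps/2-1/m$. Make $O(\ln m)$ runs in parallel and keep the cheapest feasible
result. Dividing $\eps$ by a suitable absolute constant completes the proof
of the Main Theorem.

\subsection{The Intuition for the Factor Four}

At a vertex of $P$, the cut tree has as many edges as there are fractional
edges in the graph, so its nodes hold about two edge-ends each. Only nodes of
degree three or more can hold fewer, and there are fewer than $\nu$ of them.
This leaves at most $2\nu$ spare ends, however large the tree is. A leaf
whose edges all have value below $1/4$ needs five of them, and so uses three
spare ends. At most $2\nu/3$ leaves can do this. Lemma \ref{progressLemma}
extends this kind of accounting from the leaves to arbitrary sets. A set that
remains deficient must either use more than two spare ends or contain two
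disjoint sets that were deficient before.

\subsection{Using Finite Precision}
\label{precisionSec}

The flow subroutines need numbers of polylogarithmic length. In
\S\ref{lpSec}, round the vectors $u$ of Lemma \ref{lpLemma} up to an
inverse-polynomial dyadic grid. Take $\Delta$ to be a power of two, and round
$\rho$ up to a power of two, which at most doubles $\alpha$. By the
integrality of flows, all later capacities remain on an inverse-polynomial
grid.

In \S\ref{walkSec}, store $x$ and the projection onto $U$ exactly. Compute
each step to $L^2$ bits, project it exactly onto $U$, and choose its sign by
a fair coin. Frozen slacks and expected costs are then preserved exactly.
Give the flow subroutines capacities rounded up to $L^2$ bits. These errors
are negligible next to $\beta$, $\zeta$, and the singular values of $B$, all
of which are at least $e^{-O(L)}$.

The comparisons have room for such errors. In Lemma \ref{freezeLemma}, use
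the threshold $2\gamma$ for arcs and $3\gamma$ for unit vectors. Accept $\xi$
as good only if both computed gauges are at most $99$, so that $x$ stays in
$P$ exactly. The normalization $\ell(B)=1$ is needed only to
inverse-polynomial relative accuracy, which sampling provides.

\end{document}
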